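\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\cum}{\operatorname{cum}}
\newcommand{\hh}{\widetilde h}

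\title{Debye screening in higher order plasmas and a rigidity hierarchy
of isometry-invariant Gibbs point fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-component plasma in $\R^d$, $d\ge2$, whose pair potential is the Green function of a radial elliptic operator of degree greater than $d$, such as $(-\Delta)^m$ with $2m>d$. These potentials can grow like arbitrarily high powers of the distance. We prove that at high temperature the interaction is screened exponentially. The periodic $N$-particle ensembles converge, without passing to a subsequence, to an isometry-invariant point field all of whose truncated correlations decay exponentially. For $m\ge2$ its structure factor vanishes to order exactly $2m$, and its fluctuations converge to the polyharmonic Gaussian field. We then find the conditional law in a bounded set given the exterior. The exterior determines the moments of order at most $\lfloor m-d/2\rfloor$, and subject to these moments the law is an explicit Gibbs measure comparable to a conditioned Poisson process. Thus, in every dimension $d\ge2$, every finite level of rigidity is attained, with tolerance, by a homogeneous, isotropic and exponentially clustering equilibrium state of a pair interaction.
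\end{abstract}

\textbf{Keywords}: Gibbs property; Rigidity phenomena; Tolerance; Debye screening; One-component plasma; Cluster expansion; Hyperuniformity.

\section{Introduction}

\subsection{Spatial conditioning and the levels of rigidity}

For a strongly correlated point field, the configuration outside a bounded set $\D$ may determine some statistics of the configuration inside. Following Ghosh and Peres \cite{GP}, such statistics are called \emph{rigid}, and the absence of further constraints is called \emph{tolerance}. For the Ginibre ensemble only the number of points is rigid; this is level $0$. For the zeros of the planar Gaussian analytic function (GAF) the centre of mass is rigid as well; this is level $1$.

Ghosh and Krishnapur \cite{GK} introduced the $\alpha$-GAFs, whose zeros have rigid power sums up to order $\lfloor1/\alpha\rfloor$. Gangopadhyay, Ghosh and Tan \cite{GGT} proved the matching tolerance. They obtained it from a \emph{generalized Gibbs property}: the conditional law is comparable to a Gibbs measure on the manifold cut out by the rigid moments.

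\subsection{The hierarchy in statistical mechanics}

For $\alpha\ne1$ the $\alpha$-GAF zeros are not translation invariant, and they are not defined through a pair interaction. The authors of \cite{GGT} point to the interest of realizing the higher levels in models related to statistical physics. Lachi\`eze-Rey \cite{LR} gave a spectral criterion for the rigidity of moments, built lattice-like stationary examples, and raised the problem of finding disordered ones. Further stationary constructions with high order hyperuniformity and rigidity are due to Lotz and Klatt \cite{LK} and Bj\"orklund \cite{Bj}. To our knowledge, these works do not describe conditional laws. For pair interactions, exact descriptions are known at level $0$, notably for $\mathrm{Sine}_\beta$ \cite{DHLM} and for limit points of the planar Coulomb gas \cite{Le}.

This leaves the question whether the whole hierarchy can occur in a \emph{fluid}, that is, in an equilibrium state which is homogeneous, isotropic and has a finite correlation length. We show that it does.

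\subsection{Higher order plasmas}

We replace the Laplacian of electrostatics by an operator of higher order. In the plane the basic examples are the pair potentials
\[
 v(x)=(-1)^{k+1}|x|^{2k}\log|x|,\qquad k=1,2,\dots,
\]
with a neutralizing background. The value $k=0$ would give the Coulomb gas, and $k=1$ gives the elastic interaction of disclinations \cite{BNT}. We prove that at high temperature the $k$-th gas is a fluid which is rigid at level exactly $k$. For $k=1$ it has the same rigid statistics as the GAF zeros and, up to a constant, the same fluctuation field \cite{ST}.

\subsection{Debye screening}

The main work is to prove screening. For three-dimensional Coulomb systems this was done by Brydges \cite{Br}, Brydges and Federbush \cite{BF} and, for jellium, Imbrie \cite{Im}. Boursier and Lebl\'e \cite{BL} recently established a fluid phase for the planar one-component plasma. We know of no such result for the higher order potentials above.

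From \cite{Br,BF,Im} we take the sine-Gordon representation and its decomposition according to the well $2\pi n$ in which the field lies. A new difficulty appears for $m\ge2$. The Gaussian part of the action vanishes on polynomials of degree less than $m$. The field can therefore cross arbitrarily many wells at a bounded cost per unit volume, and the action does not control the sizes of the jumps. We overcome this with a coercivity inequality for $m$-th differences (Proposition~\ref{p:coer}). We combine it with a finite range factorization of the screened covariance whose error involves only $m$-th derivatives (Lemma~\ref{l:fact}). One application of the Gaussian transport inequality then bounds every term of the expansion.

Our results concern high temperature and periodic boundary conditions. We make no claim about low temperature, or about uniqueness among all Gibbs states.

\section{Gibbsian structure of the higher order plasmas}

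\subsection{The finite particle ensembles}

We write $\hat f(p)=\int f(x)e^{-ip\cdot x}dx$, identify a configuration $X$ with its counting measure, and put $X(f)=\sum_{x\in X}f(x)$. Throughout, $d\ge2$.

\begin{definition}[The plasma with symbol $\omega$]
Let $\omega(p)$, $p\in\R^d$, be a real polynomial in $|p|^2$, of degree greater than $d$ in $p$. Assume that $\omega(p)>0$ for $p\neq0$ and that
\[
 \omega(p)=\omega_0|p|^{2m}+O(|p|^{2m+2})\quad(p\to0),\qquad \omega_0>0,\quad m\ge1.
\]
For $\rho>0$ let $\T=\R^d/L\Z^d$, where $\rho L^d=N$. Put
\[
 v_N(x)=\frac1N\sum_{p\in\frac{2\pi}L\Z^d\setminus\{0\}}\frac{e^{ip\cdot x}}{\omega(p)},
 \qquad H_N=\frac12\sum_{i,j=1}^N v_N(x_i-x_j).
\]
The process $\X_N$ consists of $N$ points of $\T$ with joint density proportional to $e^{-H_N}$.
\end{definition}

For $\omega=|p|^{2m}$, a dilation turns $\X_N$ into the gas of unit density whose potential is the Green function of $(-\Delta)^m$, at inverse temperature $\beta=\rho^{-2m/d}$. So large $\rho$ means high temperature.

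\subsection{The infinite volume limit}

We denote the truncated correlation functions of $\X_N$ by $\varrho^T_{n,N}$. A function of the configuration is \emph{local} if it depends only on the points in a fixed ball.

\begin{theorem}[Debye screening]\label{t:screen}
There are $\rho_0,c>0$, depending only on $d$ and $\omega$, such that the following hold for every $\rho\ge\rho_0$.
\begin{enumerate}[(a)]
\item There is a point process $\X_\infty$ on $\R^d$ such that $\E G(\X_N)\to\E G(\X_\infty)$ for every bounded measurable local $G$. It has intensity $\rho$, is invariant under all isometries, and is mixing.
\item There is $C=C(d,\omega,\rho)$ such that, for all large $N$, including $N=\infty$, and all $n$,
\[
 |\varrho^T_{n,N}(x_1,\dots,x_n)|\le (Cn)^n\exp\Big(-c\max_{i,j}\operatorname{dist}(x_i,x_j)\Big)\quad\text{a.e.}
\]
On every bounded set, $\|\varrho^T_{n,N}-\varrho^T_{n,\infty}\|_\infty=O(e^{-cL})$.
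\item The structure factor $S(p)=1+\rho^{-1}\int\varrho^T_{2,\infty}(0,x)e^{-ip\cdot x}dx$ satisfies $S(p)\le C\min(1,|p|^{2m})$. If $m\ge2$, then $S(p)/\omega(p)\to1$ as $p\to0$, and for real $f\in C_c^\infty(\R^d)$,
\[
 t^{m-d/2}\Big(\X_\infty\big(f(\cdot/t)\big)-\rho t^d\!\int f\Big)\ \Longrightarrow\
 \mathcal N\Big(0,\ \rho\,\omega_0\!\int|\nabla^mf|^2\Big)\qquad(t\to\infty).
\]
\end{enumerate}
\end{theorem}

\subsection{Rigidity, tolerance and the conditional law}

\begin{notation}
Assume $2m\ge d$ and let $k=\lfloor m-d/2\rfloor$. For a bounded Borel set $\D$, let $\X_\inn$ and $\X_\out$ be the restrictions of $\X_\infty$ to $\D$ and $\D^c$. For a finite configuration $Y$ put $\M(Y)=(\sum_{y\in Y}y^\alpha)_{|\alpha|\le k}$. Let $\mathfrak P_\D(\,\cdot\mid\mathbf s)$ be the regular conditional law of the unit Poisson process on $\D$ given $\M=\mathbf s$.

Fix a smooth radial $\chi:\R^d\to[0,1]$, equal to $1$ on $B_{1/2}$ and supported in $B_1$. Let $v^{(j)}$ have Fourier transform $(1-\chi(2^jp))/(\rho\,\omega(p))$. It is continuous and rapidly decreasing. Put
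\[
 H^{(j)}(Y\mid\X_\out)=\sum_{\{y,y'\}\subset Y}v^{(j)}(y-y')+\sum_{y\in Y}\sum_{x\in\X_\out}v^{(j)}(y-x).
\]
\end{notation}

\begin{theorem}[The Gibbsian structure of the limit]\label{t:gibbs}
Let $2m\ge d$ and $\rho\ge\rho_0$. For every bounded Borel set $\D$:
\begin{enumerate}[(a)]
\item $\M(\X_\inn)=\mathbf s(\X_\out)$ a.s., for a measurable function $\mathbf s$.
\item Almost surely, $H^{(j)}(Y\mid\X_\out)-H^{(j)}(\X_\inn\mid\X_\out)$ converges to a bounded function $\mathcal H(Y)$, uniformly over the configurations $Y$ in $\D$ with $\M(Y)=\mathbf s(\X_\out)$. Moreover,
\begin{equation}\label{e:dlr}
 \mathbb P(\X_\inn\in dY\mid\X_\out)\ \propto\ e^{-\mathcal H(Y)}\,\mathfrak P_\D\big(dY\mid\mathbf s(\X_\out)\big).
\end{equation}
\item If $\D$ is a large enough ball and $P$ is a real polynomial of degree greater than $k$, then $\X_\inn(P)$ is not rigid.
\end{enumerate}
\end{theorem}

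The configuration $\X_\inn$ enters $\mathcal H$ only through an additive constant. Since $\mathcal H$ is bounded, \eqref{e:dlr} contains the generalized Gibbs property of \cite{GGT}, and tolerance subject to $\M$.

\begin{corollary}
For every $d\ge2$ and $k\ge0$ there is an isometry-invariant Gibbs point field on $\R^d$ with a pair interaction and exponentially decaying correlations, whose moments of order at most $k$ are rigid and which is tolerant subject to them.
\end{corollary}

\begin{proof}
Take $m=k+\lceil d/2\rceil$ and $\omega=|p|^{2m}$. If $2m=d$, take $\omega=|p|^d+|p|^{d+2}$ instead.
\end{proof}

\begin{remark}
In the plane, $\M$ consists of all the sums $\sum z^a\bar z^b$ with $a+b\le k$. The rigid moments of the $\alpha$-GAF zeros are the holomorphic ones. The two notions of level agree for $k\le1$.
\end{remark}

\section{The limiting procedure}\label{s:steps}

We prove Theorem~\ref{t:screen} by a three step procedure. Step 1 writes the generating functional of $\X_N$ in terms of white noise and a discrete height function. Step 2 turns this into a gas of polymers and bounds their weights. Step 3 gives a convergent expansion of the logarithm. We state the results here and prove them in Sections~\ref{s:one}--\ref{s:three}.

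\paragraph{The parameters.}
Until Section~\ref{s:main}, the constants $a,c,C$ depend only on $d$ and $\omega$. We first choose a small $\varepsilon$, which fixes a range $R$; the constants $C_R$ may depend on this choice. We then choose a small $\delta$, and finally take $\rho$ and $L$ large. Unmarked norms and brackets are those of $L^2(\T)$.

\subsection{Step 1: the representation}

\begin{lemma}[Finite range factorization]\label{l:fact}
There is $a>0$ with the following property. For each $\varepsilon\in(0,1)$ there are $R\ge1$, a real radial $\kappa\in L^2(\R^d)$ supported in $B_R$, and a real smooth radial $r$, such that:
\begin{enumerate}[(i)]
\item $\hat\kappa^2(1+\omega)=1+|p|^{2m}\hat r$, \ $0<\hat\kappa\le1$, and $\|\kappa\|_2\le C$;
\item $|\partial^\alpha r(x)|\le\varepsilon e^{-3a|x|}$ for $|\alpha|\le2m+2d$;
\item $q:=\delta_0-\kappa*\kappa$ satisfies $c\min(1,|p|^{2m})\le\hat q\le1$, and $q=(-\Delta)^mq_0$ for a distribution $q_0$ supported in $B_{2R}$.
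\end{enumerate}
\end{lemma}

\begin{notation}[Cells and heights]
Tile $\T$ by cubes $Q$ of side $\ell\in[1,2]$, called \emph{cells}. We allow the period lattice of $\T$ to be any rotated copy of $L\Z^d$ contained in $\ell\Z^d$. Distances between cells are measured in lattice steps, in the maximum norm. We write $\bar f_Q$ for the mean of $f$ over $Q$.

A \emph{height} $h$ assigns a number $h_Q\in2\pi\Z$ to each cell. A \emph{jump} is a pair of cells with a common face and different heights. Let $\mathrm D^jh$ be the array of $j$-th lattice differences, and put
\[
 \En(h)=\#\{\text{jumps of }h\}+\sum_Q|\mathrm D^mh(Q)|^2 .
\]
We use the smooth linear interpolation $h\mapsto\hh$ of Appendix~\ref{a:interp}. It satisfies $\int\hh=\ell^d\sum h_Q$. Its values on $Q$ depend only on the heights in a box $Q^*\supset Q$ of bounded size, which we take to contain all cells within distance $m$ of $Q$. If $h_{Q'}=\bar P_{Q'}$ on $Q^*$ for a polynomial $P$ of degree less than $m$, then $\hh=P$ on $Q$. Consequently
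\begin{equation}\label{e:interp}
 \|\nabla^m\hh\|^2\le C\En(h),\qquad \|\nabla\hh\|_\infty\le C\En(h)^m .
\end{equation}
\end{notation}

\begin{notation}[The local factors]
Let $\xi$ be white noise on $\T$ with covariance $\rho^{-1}\delta_0$. Given $h$, put
\[
 \eta=\hh+\xi,\qquad\phi=\kappa*\eta,\qquad\psi=\kappa*\xi,
\]
\[
 I(h)=\frac\rho2\langle\hh,q*\hh\rangle+\rho\langle\xi,q*\hh\rangle+i\rho\int\hh,
\]
\[
 f_Q=\one\big[\bar\eta_Q-h_Q\in(-\pi,\pi]\big]\exp\Big(\rho\int_Q\big(e^{i\phi}-1-i\psi+\tfrac12\psi^2\big)\Big).
\]
Write $\nabla^m\eta=\sum_Q\zeta_Q$, where $\zeta_Q=\nabla^m(\one_Q\xi)+\one_Q\nabla^m\hh$. A \emph{bond} $b$ is an ordered pair $(Q,Q')$ of cells of $\R^d$, possibly equal, taken modulo simultaneous translation by periods. Its length $|b|$ is the distance between the two cells. Put $V_b=\frac\rho2\langle\zeta_Q,r*\zeta_{Q'}\rangle_{\R^d}$, so that $\sum_bV_b=\frac\rho2\langle\nabla^m\eta,r*\nabla^m\eta\rangle$.
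\end{notation}

For $u\in L^1(\T)$ define
\begin{equation}\label{e:Z}
 Z(u)=\sum_h\E\Big[e^{-I(h)}\prod_Qf_Q\prod_be^{-V_b}\,\exp\Big(\rho\int ue^{i\phi}\Big)\Big].
\end{equation}
The sum is over heights modulo constants, which makes sense because $\rho L^d$ is an integer. Let $\cum^*_n$ denote the $n$-th cumulant for the normalized complex measure that \eqref{e:Z} defines at $u=0$.

\begin{proposition}\label{p:rep}
We have $Z(0)>0$ and $\E\prod_{x\in\X_N}(1+u(x))=Z(u)/Z(0)$. For smooth real $f$ and $n\ge2$, with $J=\rho\,\omega(-i\nabla)f$,
\begin{equation}\label{e:cum}
 \cum_n\X_N(f)=\one_{n=2}\langle f,J\rangle+(-i)^n\cum_n^*\langle\phi,J\rangle .
\end{equation}
\end{proposition}

To use \eqref{e:cum}, we allow extra factors $\prod_{i=1}^n(1+s_iO_{Q_i})$ inside \eqref{e:Z}. Here, for a smooth vector field $\mathbf j$,
\[
 O_Q=\int_Q\big(\mathbf j\cdot\nabla\hh-\xi\operatorname{div}\mathbf j\big),\qquad\text{so that}\quad\sum_QO_Q=\langle\nabla\eta,\mathbf j\rangle .
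\]
With $\|\mathbf j\|_Q=\|\mathbf j\|_{C^{d+1}(Q^*)}$, we always assume
\begin{equation}\label{e:small}
 \rho\|u\|_1\le\delta,\qquad |s_i|\,\|\mathbf j\|_{Q_i}\le\delta_n,
\end{equation}
where $\delta_n$ is small in terms of $\delta$ and $n$.

\subsection{Step 2: the polymers}

\begin{proposition}[Coercivity]\label{p:coer}
For every height $h$ and every real $g\in L^2(\T)$,
\[
 \|g-\hh\|^2+\En(h)\le C\Big(\langle g,q*g\rangle+\int\big(1-\cos(\kappa*g)\big)+\sum_Q\big(|\bar g_Q-h_Q|-\pi\big)_+^2\Big).
\]
\end{proposition}

The \emph{halo} of a cell $Q$ is the set of cells within distance $R_1=R+C$ of it. Here $C$ is so large that $\eta$ and $\phi$ on $Q$ depend only on $\xi$ and $h$ in the halo. The \emph{core} of a set of jumps is the union of the halos of their cells. Its \emph{territory} is the union of the halos of the cells in the core.

Link two jumps if their territories meet. This splits the jumps of $h$ into components. A component with $j$ jumps has a territory of diameter at most $CR_1j$. Call it \emph{large} if $C_1R_1j\ge dL$. We choose $C_1\ge C$ so that the territories of all other components have Euclidean diameter less than $L/4$.

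\begin{definition}[Contours]
A \emph{contour} is a nonconstant height, modulo constants, which either has a single component that is not large, or has only large components. In the second case we add to its territory an extra site $\infty$, the same for all such contours.
\end{definition}

\begin{lemma}\label{l:cont}
Every height is, modulo constants, a sum of contours $\gamma_i$ with disjoint territories in exactly one way. Moreover $\En(h)=\sum\En(\gamma_i)$ and $e^{-I(h)}=\prod e^{-I(\gamma_i)}$.
\end{lemma}

We now list five kinds of \emph{atoms}. Each has a factor, a territory, a length and a majorant $w$.
\[
\begin{array}{l|l|l|l|l}
\text{atom}&\text{factor}&\text{territory}&\len&w\\ \hline
\text{contour }\gamma&e^{-I(\gamma)}\prod_{Q\in\text{core}}f_Q&\text{as above}&C_1R_1\En(\gamma)&e^{-c\rho\En(\gamma)}\\
\text{cell }Q&f_Q-1&\text{halo of }Q&2R_1&C_R\rho^{-1/2}\\
\text{bond }b&e^{-V_b}-1&\text{its two ends}&|b|&C\sqrt\varepsilon\,e^{-2a|b|}\\
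\text{source at }Q&\exp(\rho\int_Que^{i\phi})-1&\text{halo of }Q&2R_1&C\delta\\
\text{insertion }i&s_iO_{Q_i}&\{Q_i\}&0&C\delta/n
\end{array}
\]
A finite set of atoms is \emph{admissible} if its contours have disjoint territories and none of its cell atoms lies in the core of one of its contours. Its factors are evaluated with $h$ equal to the sum of its contours.

A \emph{polymer} $\mathcal P$ is a nonempty admissible set which is connected under overlap of territories. Its territory is the union of those of its atoms, and its length is the sum of their lengths. The length bounds the distance between any two cells of the territory. Let $F_{\mathcal P}$ be the product of the factors, and put $z(\mathcal P)=\E F_{\mathcal P}$.

\begin{proposition}\label{p:poly}
There is $\tau>1$ such that, for small $\varepsilon$ and $\delta$ and for $\rho$ large in terms of $\varepsilon$, every polymer satisfies
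\begin{equation}\label{e:zbound}
 \big(\E|F_{\mathcal P}|^\tau\big)^{1/\tau}\le\prod_{\mathfrak a\in\mathcal P}w(\mathfrak a).
\end{equation}
\end{proposition}

\subsection{Step 3: the expansion}

A \emph{cluster} is a finite set of polymers which is connected under overlap of territories. Its territory and length are again the union and the sum.

\begin{proposition}\label{p:exp}
One can choose $\varepsilon,\delta,\rho_0$ so that, for $\rho\ge\rho_0$, large $L$, and under \eqref{e:small}, we have $Z\ne0$ and
\begin{equation}\label{e:exp}
 \log Z=\sum_{\mathcal C}\Phi(\mathcal C),\qquad
 \sum_{\mathcal C:\ Q\in\text{territory of }\mathcal C}|\Phi(\mathcal C)|\,e^{a\len\mathcal C}\le1\quad\text{for every cell }Q.
\end{equation}
Here $\Phi(\mathcal C)$ is an analytic function of the weights $z(\mathcal P)$, $\mathcal P\in\mathcal C$, determined by the overlap graph of $\mathcal C$.
\end{proposition}

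\section{Proofs of the results in Step 1}\label{s:one}

\subsection{Proof of Lemma~\ref{l:fact}}

Extend $|p|^2$ to complex $p$ as $p\cdot p$. For small $a$ we have $\operatorname{Re}(1+\omega)\ge c(1+|\operatorname{Re}p|)^{\deg\omega}$ on the tube $|\operatorname{Im}p|\le5a$. On this tube the function
\[
 \hat g(p)=\frac{1-(1+\omega)^{-1/2}}{|p|^{2m}}=\frac{\omega/|p|^{2m}}{\sqrt{1+\omega}\,\big(1+\sqrt{1+\omega}\big)}
\]
is holomorphic, and $|\partial^\alpha\hat g|\le C_\alpha(1+|\operatorname{Re}p|)^{-2m-|\alpha|}$. Shifting the plane of integration shows that $g$ is smooth off the origin, with $|\partial^\alpha g(x)|\le C_\alpha e^{-4a|x|}$ for $|x|\ge1$.

Let $t=(1-\chi(\cdot/R))g$. As $R\to\infty$, the product of $\hat t$ with any polynomial tends to zero uniformly on $|\operatorname{Im}p|\le3a$. Put $\kappa=\delta_0-(-\Delta)^m(g-t)$, which is supported in $B_R$. Then $\hat\kappa=(1+\omega)^{-1/2}+|p|^{2m}\hat t$, and the identity in (i) holds with
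\[
 \hat r=2\hat t\sqrt{1+\omega}+|p|^{2m}(1+\omega)\hat t^{\,2}.
\]
For large $R$, another shift of the plane of integration gives (ii). Also $0<\hat\kappa\le2(1+\omega)^{-1/2}$, and the right side is in $L^2$ because $\deg\omega>d$. Since $\omega\ge c|p|^{2m}$, the formula
\[
 \hat q=\frac{\omega-|p|^{2m}\hat r}{1+\omega}
\]
gives the lower bound in (iii), and hence $\hat\kappa\le1$. Finally, take $q_0=(\delta_0+\kappa)*(g-t)$. \qed

\subsection{Proof of Proposition~\ref{p:rep}}

Let $\phi=\phi_0+\theta$, where $\phi_0$ is a centred Gaussian field with covariance $v_N$ and $\theta$ is independent and uniform on $[0,2\pi)$. Then $e^{-H_N}=\E e^{i\sum\phi_0(x_j)}$ and $\rho\int\phi=N\theta$. Integrating first over $\theta$ gives
\begin{equation}\label{e:sg}
 \E\exp\Big(\rho\int\big((1+u)e^{i\phi}-1-i\phi\big)\Big)=\frac{e^{-N}\rho^N}{N!}\int_{\T^N}e^{-H_N}\prod_j(1+u(x_j))\,dx .
\end{equation}

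Write $\phi=\kappa*\eta$. The nonconstant Fourier modes of $\eta$ have inverse variances
\[
 \rho\hat\kappa^2\omega=\rho\big(1+|p|^{2m}\hat r-\hat\kappa^2\big).
\]
Give the constant mode Lebesgue measure on all of $\R$. The function $|p|^{2m}\hat r-\hat\kappa^2$ is summable over the modes and equals $-1$ at $p=0$. So the resulting $\sigma$-finite measure has a density with respect to the law of $\xi$, proportional to
\[
 \exp\Big(\frac\rho2\|\kappa*\eta\|^2-\frac\rho2\langle\nabla^m\eta,r*\nabla^m\eta\rangle\Big).
\]

This measure and the integrand of \eqref{e:sg} are invariant under $\eta\mapsto\eta+2\pi$. We may therefore integrate over any fundamental domain of this shift. Define $h$ by $\bar\eta_Q-h_Q\in(-\pi,\pi]$, and use the domain where $h$ vanishes on a fixed cell. On the event corresponding to $h$, substitute $\eta=\hh+\xi$. The Cameron--Martin factor is $\exp(-\rho\langle\xi,\hh\rangle-\frac\rho2\|\hh\|^2)$. We have
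\[
 \|\hh\|^2+2\langle\xi,\hh\rangle-\|\kappa*\eta\|^2=\langle\hh,q*\hh\rangle+2\langle\xi,q*\hh\rangle-\|\psi\|^2,
 \qquad\int\phi=\int\hh+\int\psi .
\]
Hence \eqref{e:sg} equals a positive constant times $Z(u)$.

Now take $u=0$ and insert the factor $e^{-it\langle\phi,J\rangle}$, which is also invariant under the shift. The function $v_N*J$ equals $f$ minus its mean. The Gaussian integral therefore multiplies the right side of \eqref{e:sg} by
\[
 e^{-t^2\langle f,J\rangle/2}\,\E e^{t(\X_N(f)-\rho\int f)}.
\]
Taking logarithms and differentiating at $t=0$ gives \eqref{e:cum}. \qed

\section{Proofs of the results in Step 2}

\subsection{Proof of Proposition~\ref{p:coer}}

For real polynomials $P$ of degree less than $m$ we have
\begin{equation}\label{e:poly}
 \int_{Q^*}(1-\cos P)\ge c\min\Big(1,\ \min_{n\in\Z}\|P-2\pi n\|_{L^\infty(Q^*)}^2\Big).
\end{equation}
Indeed, by van der Corput's estimate for polynomial phases \cite[Ch.~VIII]{St}, $\int_{Q^*}e^{iP}\to0$ as the nonconstant part of $P$ tends to infinity. The remaining polynomials form a compact set modulo $2\pi$. On this set the left side vanishes only at the constants $2\pi n$, and near them it is comparable to $\|P-2\pi n\|_{L^2(Q^*)}^2$. This proves \eqref{e:poly}.

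Let $\Sigma$ be the expression in parentheses in the proposition. Since $(1-\hat\kappa)^2\le\hat q$,
\begin{equation}\label{e:close}
 \|g-\kappa*g\|^2\le\langle g,q*g\rangle .
\end{equation}
Split $g=g_1+g_2$ into the frequencies $|p|\le1$ and $|p|>1$. Then $\|\nabla^mg_1\|^2+\|g_2\|^2\le C\Sigma$. By Poincar\'e's inequality there are polynomials $P_Q$ of degree less than $m$ with $\sum_Q\|g-P_Q\|^2_{L^2(Q^*)}\le C\Sigma$. Put
\[
 e_Q=\|g-P_Q\|^2_{L^2(Q^*)}+\int_{Q^*}(1-\cos P_Q)+\sum_{Q'\subset Q^*}\big(|\bar g_{Q'}-h_{Q'}|-\pi\big)_+^2 .
\]
The inequality $1-\cos x\le2(1-\cos y)+(x-y)^2$ and \eqref{e:close} give $\sum e_Q\le C\Sigma$. So it is enough to bound the contribution of each $Q$ to the left side of the proposition by $Ce_Q$. Fix a small constant $c_0$.

Suppose first that $e_Q\le c_0$. By \eqref{e:poly}, $\|g-2\pi n\|^2_{L^2(Q^*)}\le Ce_Q$ for some $n$. Hence $|h_{Q'}-2\pi n|\le\pi+C\sqrt{c_0}<2\pi$ on $Q^*$, and so $h\equiv2\pi n$ there. Thus $Q$ contributes nothing to $\En(h)$, and $\|g-\hh\|^2_{L^2(Q)}\le Ce_Q$.

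Suppose next that $e_Q>c_0$. On $Q^*$, the height differs from the cell means of $P_Q$ by at most $\pi+C\sqrt{e_Q}\le C'\sqrt{e_Q}$. These cell means have vanishing $m$-th differences, and their interpolation is $P_Q$. Therefore
\[
 1+|\mathrm D^mh(Q)|^2+\|\hh-P_Q\|^2_{L^2(Q)}\le Ce_Q,
\]
which gives the required bound. \qed

\subsection{Proof of Lemma~\ref{l:cont}}

The jumps around an elementary lattice square are linked. So the restriction of $\mathrm Dh$ to a component is a closed lattice $1$-form. If the component is not large, this form lifts to a finitely supported closed form on $\Z^d$. Its primitive is constant outside a box, because the complement of a box is connected when $d\ge2$. The primitive therefore defines a contour on $\T$.

Subtracting all these contours from $h$ leaves either a constant or one contour with only large components. The decomposition is unique, since two contours of the latter kind share the site $\infty$. Additivity of $\En$ is clear. For $i\ne j$,
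\[
 \langle\widetilde\gamma_i,q*\widetilde\gamma_j\rangle=\langle\nabla^m\widetilde\gamma_i,q_0*\nabla^m\widetilde\gamma_j\rangle=0,
\]
because the two functions in the second bracket are supported in disjoint territories. \qed

\subsection{Proof of Proposition~\ref{p:poly}}

Let $h$ be the sum of the contours of $\mathcal P$ and let $\mathcal K$ be the union of their cores. Let $\mathcal A$ be the set of cell atoms. Let $\mathcal B$ be the set of cells which are ends of bonds or carry insertions. Define
\[
 T_Q(\xi)=\|\psi\|_{L^3(Q)}+|\bar\xi_Q|,\qquad A_Q(\xi)=\|\one_Q\xi\|_{H^{-d}(\R^d)},\qquad B_Q=A_Q+\|\nabla^m\hh\|_{L^2(Q)} .
\]
Here $T_Q$ and $A_Q$ are seminorms. For $y\in L^2(\T)$ we have
\begin{equation}\label{e:semi}
 \rho\,\E\big(T_Q^2+A_Q^2\big)\le C,\qquad\sum_QT_Q(y)^2\le C_R\|y\|^2,\qquad\sum_QA_Q(y)^2\le\|y\|^2 .
\end{equation}

\paragraph{Extracting the small factors.}
If $Q\notin\mathcal K$, then $\eta=h_Q+\xi$ and $\phi=h_Q+\psi$ on $Q$. Taylor's formula and the inequality $|e^z-1|\le|z|\max(1,|e^z|)$ give, for any $\theta\in(0,1)$,
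\[
 |f_Q-1|\le\rho T_Q^3\max(1,|f_Q|)\le C\theta^{-3/2}\rho^{-1/2}e^{\theta\rho T_Q^2}\max(1,|f_Q|).
\]
This also holds when the indicator in $f_Q$ vanishes, since then $T_Q\ge\pi$.

For a bond $b=(Q,Q')$, we have $\|\zeta_Q\|_{H^{-m-d}}\le CB_Q$. Lemma~\ref{l:fact}(ii) then gives $|V_b|\le C\rho\varepsilon e^{-3a|b|}B_QB_{Q'}$. We use
\[
 |e^{-V_b}-1|\le\lambda_b^{-1}e^{2\lambda_b|V_b|},\qquad\lambda_b=\varepsilon^{-1/2}e^{2a|b|},
\]
and note that $\sum_{b\in\mathcal P}2\lambda_b|V_b|\le C\sqrt\varepsilon\rho\sum_{\mathcal B}B_Q^2$.

A source factor has modulus at most $2\delta$. By \eqref{e:interp}, $|O_Q|\le C\|\mathbf j\|_Q(A_Q+\En(h)^m)$. So, for small $\delta_n$,
\[
 |s_iO_{Q_i}|\le(\delta/n)\exp\big((A_{Q_i}^2+\En(h))/n\big).
\]

For $\mathcal K\subset\mathcal X\subset\mathcal K\cup\mathcal A$ put
\[
 U_{\mathcal X}(\xi)=\langle\hh,q*\hh\rangle+2\langle\xi,q*\hh\rangle+\int_{\mathcal X}\big(2(1-\cos\phi)-\psi^2\big).
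\]
Call $\mathcal X$ \emph{allowed} for $\xi$ if $|\bar\eta_Q-h_Q|\le\pi$ for all $Q\in\mathcal X$. Assume $\sqrt\varepsilon\rho\ge1$. The bounds above show that $|F_{\mathcal P}|$ is at most $e^{G(\xi)}$ times the product of the prefactors $C\theta^{-3/2}\rho^{-1/2}$, $\lambda_b^{-1}$, $2\delta$ and $\delta/n$, where
\[
 G(\xi)=\max_{\mathcal X\text{ allowed}}\Big(-\frac\rho2U_{\mathcal X}(\xi)\Big)+\theta\rho\sum_{\mathcal A}T_Q^2+C\sqrt\varepsilon\rho\sum_{\mathcal B}B_Q^2+\En(h).
\]
An empty maximum is $-\infty$.

\paragraph{Stability.}
Let $y\in L^2(\T)$, and let $\mathcal X$ be allowed for $\xi+y$. Put $g=\hh+y$. Expanding $\langle g,q*g\rangle$ gives
\[
 W:=U_{\mathcal X}(y)+\|y\|^2=\langle g,q*g\rangle+2\int_{\mathcal X}\big(1-\cos(\kappa*g)\big)+\int_{\mathcal X^c}(\kappa*y)^2 .
\]
All three terms on the right are nonnegative.

For $Q\in\mathcal X$ we have $(|\bar g_Q-h_Q|-\pi)_+\le|\bar\xi_Q|$. A cell $Q\notin\mathcal X$ lies outside $\mathcal K$. On such a cell, $2(1-\cos(\kappa*g))\le(\kappa*y)^2$ and
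\[
 g-h_Q=y=\kappa*y+(g-\kappa*g).
\]
Hence Proposition~\ref{p:coer} and \eqref{e:close} give
\begin{equation}\label{e:W}
 \|y\|^2+\En(h)\le C\Big(W+\sum_{\mathcal X}\bar\xi_Q^{\,2}\Big).
\end{equation}

For $0<s<1$ and real $x,t$, we have
\[
 2(1-\cos(x+t))\ge2(1-s)(1-\cos x)-t^2/s,\qquad(x+t)^2\le(1+s)x^2+2t^2/s .
\]
The first inequality holds because $2\sin(x/2)$ is $1$-Lipschitz. Since $\|\kappa*y\|\le\|y\|$, it follows that
\[
 U_{\mathcal X}(\xi+y)+\|y\|^2\ge(1-s)W-s\|y\|^2+2\langle\xi,q*\hh\rangle-\frac3s\int_{\mathcal X}\psi^2 .
\]
Take $s$ to be a small constant and apply \eqref{e:W}. We obtain
\[
 -U_{\mathcal X}(\xi+y)\le(1-c)\|y\|^2-c\En(h)-2\langle\xi,q*\hh\rangle+C\sum_{\mathcal K\cup\mathcal A}T_Q(\xi)^2,
\]
with $c$ and $C$ independent of $\varepsilon$. Now choose $\varepsilon$ small, then $\theta$ small in terms of $R$, and then $\rho$ large. By \eqref{e:interp} and \eqref{e:semi}, the other terms of $G$ use up at most half of this margin. Thus, for some $c'\in(0,1)$ and all $y\in L^2(\T)$,
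\[
 G(\xi+y)\le\overline G(\xi)+(1-c')\frac\rho2\|y\|^2,
\]
where
\[
 \overline G(\xi)=-c'\rho\En(h)-\rho\langle\xi,q*\hh\rangle+C\rho\sum_{\mathcal K\cup\mathcal A}T_Q(\xi)^2+C\rho\sum_{\mathcal B}A_Q(\xi)^2 .
\]

\paragraph{Integration.}
Let $\tau=1/(1-c')$. Apply Lemma~\ref{l:T2} to $\tau G$ and use \eqref{e:semi}. This gives
\[
 \tau^{-1}\log\E e^{\tau G}\le\E\overline G\le-c'\rho\En(h)+C\big(|\mathcal K|+|\mathcal A|+|\mathcal B|\big).
\]
Since $|\mathcal K|\le C_R\En(h)$, the term $|\mathcal K|$ is absorbed for large $\rho$. The terms $|\mathcal A|$ and $|\mathcal B|$ cost a factor $C$ for each cell, bond and insertion. This proves \eqref{e:zbound}. \qed

\section{Proof of the result in Step 3}\label{s:three}

Let $|\mathfrak a|$ be the number of sites in the territory of an atom $\mathfrak a$. We claim that the parameters can be chosen so that, for every site $t$, including $t=\infty$,
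\begin{equation}\label{e:atoms}
 \sum_{\mathfrak a:\ t\in\text{territory of }\mathfrak a}w(\mathfrak a)\,e^{2|\mathfrak a|+a\len\mathfrak a}\le1 .
\end{equation}
The bonds contribute at most $C\sqrt\varepsilon$, and we fix $\varepsilon$ to make this small. The sources and insertions then contribute at most $C_R\delta$, and the cells at most $C_R\rho^{-1/2}$.

It remains to count contours. There are at most $C_R^j$ linked sets of $j$ jumps whose territory contains a given cell. A large component has $j\ge L/C_R$. So, for large $L$, there are at most $C_R^j$ large components of size $j$ in the whole torus. A contour is determined by $\mathrm D^mh$, because a periodic polynomial is constant. If it has $j$ jumps, this array has entries in $2\pi\Z$ and vanishes outside $Cj$ positions determined by the jumps. Hence $\sum e^{-C_R\En(\gamma)}\le1$, where the sum is over the contours whose territory contains $t$. Also $|\gamma|+\len\gamma\le C_R\En(\gamma)$ and $\En(\gamma)\ge1$. So the contribution of the contours tends to zero as $\rho\to\infty$, uniformly in $L$. This proves \eqref{e:atoms}.

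In \eqref{e:Z}, decompose $h$ by Lemma~\ref{l:cont}. Write each $f_Q$ outside the cores, each $e^{-V_b}$ and each $\exp(\rho\int_Que^{i\phi})$ as $1$ plus the factor of an atom, and multiply out. The result is a sum over admissible sets of atoms. Each factor depends only on $\xi$ in its own territory and on the contours whose territories meet it. Since white noise is independent on disjoint sets,
\[
 Z=\sum_{\substack{\{\mathcal P_i\}\\ \text{disjoint territories}}}\ \prod_iz(\mathcal P_i).
\]
The rearrangement is justified by \eqref{e:zbound}, because $\sum_{\mathfrak a}w(\mathfrak a)<\infty$ on $\T$.

Put $\widetilde w(\mathfrak a)=w(\mathfrak a)e^{|\mathfrak a|+a\len\mathfrak a}$. The sum of $\prod\widetilde w$ over the connected sets of atoms containing $\mathfrak a$ is at most $\widetilde w(\mathfrak a)e^{|\mathfrak a|}$. To see this, argue by induction on the largest permitted size of the set. Deleting $\mathfrak a$ leaves connected pieces, each containing an atom $\mathfrak a'$ that overlaps $\mathfrak a$. So the sum is at most
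\[
 \widetilde w(\mathfrak a)\exp\Big(\sum_{\mathfrak a'}\widetilde w(\mathfrak a')e^{|\mathfrak a'|}\Big)\le\widetilde w(\mathfrak a)e^{|\mathfrak a|},
\]
by \eqref{e:atoms}. Using \eqref{e:zbound} and \eqref{e:atoms} once more, we obtain the hypothesis of Theorem~\ref{t:KP}. This proves Proposition~\ref{p:exp}. \qed

\section{Proof of Theorem~\ref{t:screen}}\label{s:main}

From now on $\rho\ge\rho_0$ is fixed, and $C$ may depend on it. Put
\[
 \Lambda_N(u)=\log\E\prod_{x\in\X_N}(1+u(x)).
\]
The Taylor coefficients of $\Lambda_N$ are the functions $\varrho^T_{n,N}$. By Propositions~\ref{p:rep} and \ref{p:exp}, for $\rho\|u\|_1\le\delta$ it is the sum of $\Phi(\mathcal C)$ over the clusters containing a source.

\subsection{Decay of correlations}

Take $u=\sum_{i=1}^nt_iu_i$, where $u_i$ is supported in a cell $Q_i$, $\|u_i\|_1\le1$ and $|t_i|\le\delta/(n\rho)$. Only clusters whose territory contains all the $Q_i$ contribute to $\partial_{t_1}\cdots\partial_{t_n}\Lambda_N$. Cauchy's estimate and \eqref{e:exp} give
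\[
 \Big|\int\varrho^T_{n,N}\prod_iu_i(x_i)\,dx\Big|\le(n\rho/\delta)^n\exp\big(-a\max_{i,j}\operatorname{dist}(Q_i,Q_j)\big).
\]
This is the first bound of (b) for finite $N$.

\subsection{The limit and its symmetries}

Let $u$ have bounded support. Define $\Lambda^{(\ell)}(u)$ by the same cluster series on the grid $\ell\Z^d$ in $\R^d$. The contours are now the finitely supported heights with one component. Every polymer of this series occurs, with the same weight, on all large tori, so the same bounds hold. The clusters of length less than $cL$ which meet the support of $u$ are the same on $\T$ and on $\R^d$. Hence
\begin{equation}\label{e:conv}
 |\Lambda_N(u)-\Lambda^{(\ell)}(u)|\le Ce^{-cL},
\end{equation}
uniformly over $u$ supported in a fixed ball with $\rho\|u\|_1\le\delta$.

As combinatorial objects, the polymers on $\R^d$ do not depend on $\ell$. Realize all their factors with one white noise. Each $F_{\mathcal P}$ is then continuous in probability as a function of $\ell$, and is uniformly integrable by \eqref{e:zbound}. Therefore each $z(\mathcal P)$ is continuous in $\ell$. The majorants do not depend on $\ell$, so $\Lambda^{(\ell)}(u)$ is continuous as well.

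Given $\ell\in(1,2)$, we can tile the $N$-th torus by cells of side $\ell_N\to\ell$. By \eqref{e:conv}, $\Lambda_N(u)\to\Lambda^{(\ell)}(u)$ along the full sequence. In particular, $\Lambda=\Lambda^{(\ell)}$ does not depend on $\ell$.

It follows that the moment generating function of $\X_N(f)$, for $f\in C_c(\R^d)$, converges near the origin. So $\X_N$ converges in law, with all moments, to a process $\X_\infty$. Cauchy's estimate applied to \eqref{e:conv} completes (b). On the event that a given ball contains $n$ points, the density of these points is bounded by the $n$-th correlation function, uniformly in $N$. Together with tightness of the number of points, this upgrades weak convergence to convergence for all bounded measurable local functions. It also shows that the local laws of $\X_\infty$ are absolutely continuous with respect to the Poisson process.

Stationarity and the intensity are inherited from the torus. By \eqref{e:exp}, $\Lambda(u+u'(\cdot-x))\to\Lambda(u)+\Lambda(u')$ as $|x|\to\infty$, for small $u,u'$ of bounded support. Hence $\X_\infty$ is mixing.

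To prove isotropy, choose $\ell\in(1,2)$ with $\rho\ell^d\in\Z$. Let $O$ be an orthogonal matrix with rational entries, and let $n\to\infty$ through the multiples of its denominator. Both $n\ell\Z^d$ and $n\ell O\Z^d$ are permitted period lattices, and $O$ maps one plasma to the other. By \eqref{e:conv} both have the limit $\Lambda$. So $\X_\infty$ is invariant under $O$. Such matrices are dense in the orthogonal group, and (a) follows.

\subsection{Fluctuations}

Given $f$, put $\mathbf j=\rho\,\kappa*\omega_1(-i\nabla)\nabla f$, where $\omega_1=\omega/|p|^2$. Then $\langle\phi,J\rangle=\sum_QO_Q$. The joint cumulant of $O_{Q_1},\dots,O_{Q_n}$ is $\partial_{s_1}\cdots\partial_{s_n}\log Z$ at $u=0$, $s=0$. By \eqref{e:exp} and Cauchy's estimate, its modulus is at most
\[
 \delta_n^{-n}\exp\big(-a\max_{i,j}\operatorname{dist}(Q_i,Q_j)\big)\prod_i\|\mathbf j\|_{Q_i}.
\]
Sum over the cells and use the inequality of arithmetic and geometric means. Then \eqref{e:cum} gives
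\begin{equation}\label{e:fluct}
 \Big|\cum_n\X_N(f)-\one_{n=2}\,\rho\langle f,\omega(-i\nabla)f\rangle\Big|\le C_n\sum_Q\|\mathbf j\|_Q^n\qquad(n\ge2).
\end{equation}

For a nonzero mode $p$, let $S_N(p)=N^{-1}\E|\X_N(e^{-ip\cdot x})|^2$. By (b), $S_N$ is uniformly bounded and $S_N(p_N)\to S(p)$ when $p_N\to p$. Applying \eqref{e:fluct} to $\cos(p\cdot x)$ and $\sin(p\cdot x)$ gives
\[
 |S_N(p)-\omega(p)|\le C\omega(p)^2/|p|^2\qquad(|p|\le1).
\]
This proves the assertions on $S$. It also shows that, uniformly in $N$,
\begin{equation}\label{e:S}
 S_N(p)\le C\min(1,|p|^{2m}).
\end{equation}

Finally, apply \eqref{e:fluct} to $t^{m-d/2}f(\cdot/t)$ and let $N\to\infty$. The right side is $O(t^{d+n(1-m-d/2)})$, which tends to zero for all $n\ge2$ when $m\ge2$. The main term for $n=2$ tends to $\rho\,\omega_0\int|\nabla^mf|^2$. So the cumulants converge to those of the stated normal law, and (c) follows. \qed

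\section{Proof of Theorem~\ref{t:gibbs}}

\subsection{Rigidity}

We use the variance argument of \cite{GP}; see also \cite{LR}. Theorem~\ref{t:screen}(c) gives $\operatorname{Var}\X_\infty(f)\le C\int|\nabla^mf|^2$. Let $|\alpha|\le k$ and $f_j(x)=x^\alpha\chi(4^{-j}x)$. Since $k<m$, the functions $\nabla^mf_j$ have disjoint supports. Their $L^2$ norms are bounded, because $2|\alpha|+d\le2m$.

Let $f$ be the average of $n$ of the $f_j$, all with large $j$. Then $f=x^\alpha$ on $\D$, and $\operatorname{Var}\X_\infty(f)\le C/n$. Hence $\rho\int f-\X_\out(f)\to\X_\inn(x^\alpha)$ in $L^2$ as $n\to\infty$. This proves (a).

\subsection{The conditional law}

Following the scheme of \cite{DHLM}, we first condition on the exterior and on the rigid statistics, and then pass to the limit.

Let $X=\X_N$ with $N\le\infty$, and let $X_\inn$ be its restriction to $\D$. Let $Y$ be a configuration in $\D$ with $\M(Y)=\M(X_\inn)$, and put $\nu=Y-X_\inn$. For an even pair potential $g$, replacing $X_\inn$ by $Y$ changes the energy by
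\[
 \mathcal H_g(Y)=\int g*X\,d\nu+\frac12\iint g(x-y)\,d\nu(x)\,d\nu(y).
\]
The measure $\nu$ annihilates polynomials of degree at most $k$. Hence $\nu\otimes\nu$ annihilates polynomials in $x-y$ of degree at most $2k+1$. If $g$ is smooth and $B\supset\D$ is a ball, Taylor's formula gives
\begin{equation}\label{e:taylor}
 \sup_Y|\mathcal H_g(Y)|\le C|X_\inn|^2\Big(\sup_B|\nabla^{k+1}g*X|+\sup|\nabla^{2k+2}g|\Big).
\end{equation}

For finite $N$, let $g$ be $v_N$ minus the periodization of $v^{(j)}$. For $N=\infty$, let $g=v^{(j+1)}-v^{(j)}$. In both cases $\hat g$ is supported in $0<|p|\le2^{-j}$ and $|\hat g|\le C|p|^{-2m}$. Since $2k+2+d-2m\ge1$, we have
\[
 L^{-d}\sum_{0<|p|\le2^{-j}}|p|^{2k+2-2m}\le C2^{-j},
\]
and the same bound holds for the corresponding integral. So $\sup|\nabla^{2k+2}g|\le C2^{-j}$. By \eqref{e:S}, also $\E|\nabla^ig*X(x)|^2\le C_i2^{-j}$ for every $i\ge k+1$. Sobolev's inequality now shows that the expression in parentheses in \eqref{e:taylor} has $L^2$ norm at most $C2^{-j/2}$, uniformly in $N$.

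For $N=\infty$ these bounds are summable in $j$. Each $\mathcal H_{v^{(j)}}$ is a.s.\ bounded. So $\mathcal H_{v^{(j)}}$ converges a.s., uniformly in $Y$, to a bounded function $\mathcal H$.

For finite $N$, let $K_N$ be the Markov kernel which replaces $X_\inn$ by a sample from the law proportional to
\[
 e^{-\mathcal H_{v_N}(Y)}\,\mathfrak P_\D\big(dY\mid\M(X_\inn)\big).
\]
This is the conditional law of $X_\inn$ given the exterior and $\M(X_\inn)$. Thus $\E G(\X_N)=\E K_NG(\X_N)$ for every bounded measurable local $G$. Define $K_\infty$ in the same way using $\mathcal H$. Define $K^{j,T}$ using $v^{(j)}$ and ignoring the points outside $B_T$.

The potential $v^{(j)}$ decreases rapidly and the intensity is $\rho$. So, for fixed $j$, the ignored points and the periodic images change the energy by an amount which is small in probability, uniformly in $Y$, when $T$ and $N$ are large. Together with the bound on \eqref{e:taylor}, this gives
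\[
 \lim_{j\to\infty}\ \limsup_{T\to\infty}\ \limsup_{N\to\infty}\ \E\big|K_NG(\X_N)-K^{j,T}G(\X_N)\big|=0,
\]
and likewise with $N=\infty$. The function $K^{j,T}G$ is bounded, measurable and local. Theorem~\ref{t:screen}(a) therefore yields $\E G(\X_\infty)=\E K_\infty G(\X_\infty)$. By a monotone class argument, this holds for all bounded measurable $G$.

The kernel $K_\infty$ leaves $\X_\out$ unchanged and depends only on $\X_\out$ and $\M(\X_\inn)$. By part (a), it depends a.s.\ only on $\X_\out$. It is therefore the conditional law of $\X_\inn$ given $\X_\out$, which proves (b).

\subsection{No higher moment is rigid}

The gradients of $P$ and of the monomials $x^\alpha$, $1\le|\alpha|\le k$, are linearly independent. Let $n_0$ be their number. On configurations of $n\ge n_0$ points, the polynomial map
\[
 Y\mapsto\big(Y(P),\ (Y(x^\alpha))_{1\le|\alpha|\le k}\big)
\]
has full rank somewhere, hence almost everywhere. Its image of Lebesgue measure is thus absolutely continuous. So $Y(P)$ has no atoms under $\mathfrak P_\D(\,\cdot\mid\mathbf s)$, for almost every $\mathbf s$ with at least $n_0$ points.

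If $\rho|\D|\ge n_0$, then $|\X_\inn|\ge n_0$ with positive probability. On this event, \eqref{e:dlr} shows that the conditional law of $\X_\inn(P)$ given $\X_\out$ a.s.\ has no atoms. This proves (c). \qed

\appendix

\section{Interpolation of heights}\label{a:interp}

We use the construction of Strang and Fix \cite{SF}. By scaling, take $\ell=1$ and centre the cells at the points $x\in\Z^d$. Let $\sigma(p)=\prod_i\sin(p_i/2)/(p_i/2)$ be the Fourier transform of the indicator of a cell. Choose a real $g\in C_c^\infty$ with $\hat g\,\sigma^{m+1}=1+O(|p|^m)$ at the origin. Define $\Theta\in C_c^\infty$ by $\hat\Theta=\hat g\,\sigma^m$, and put $\hh=\sum_xh_x\Theta(\cdot-x)$.

We have $\int\Theta=1$, and $\hat\Theta$ vanishes to order $m$ on $2\pi\Z^d\setminus\{0\}$. By Poisson summation, the interpolation of the cell means of a polynomial of degree less than $m$ is that polynomial.

The linear map $h|_{Q^*}\mapsto\nabla^m\hh|_Q$ vanishes on the kernel of $\mathrm D^m$. This gives the first bound in \eqref{e:interp}. Similarly, $\|\nabla\hh\|_\infty\le C\|\mathrm Dh\|_\infty$. For $1\le j\le m$, the array $\mathrm D^jh$ has mean zero on the torus and at most $C\En(h)$ nonzero entries. So, for $1\le j<m$,
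\[
 \|\mathrm D^jh\|_\infty\le C\|\mathrm D^{j+1}h\|_1\le C\En(h)\|\mathrm D^{j+1}h\|_\infty .
\]
Since $\|\mathrm D^mh\|_\infty\le\En(h)^{1/2}$, the second bound in \eqref{e:interp} follows.

\section{Two standard tools}

The first tool is the dual form \cite{BG} of Talagrand's transport inequality \cite{Ta}. We use the inequality on an abstract Wiener space \cite{FU}: any law $\mu$ can be coupled with the law of $\xi$ so that $\frac\rho2\E\|\xi'-\xi\|^2\le\operatorname{Ent}(\mu)$. Here $\xi'\sim\mu$, and the entropy is relative to the law of $\xi$. We realize $\xi$ in a separable Banach space on which the seminorms $A_Q$ and $T_Q$ are continuous.

\begin{lemma}\label{l:T2}
Let $G$ be measurable with values in $[-\infty,\infty)$, and let $\overline G$ be integrable. If $G(\xi+y)\le\overline G(\xi)+\frac\rho2\|y\|^2$ for all $\xi$ and all $y\in L^2(\T)$, then $\log\E e^G\le\E\overline G$.
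\end{lemma}

\begin{proof}
By truncation we may assume that $G$ is bounded above, and we may assume $\E e^G>0$. Let $\mu$ have density proportional to $e^G$. In the coupling above,
\[
 \log\E e^G=\E G(\xi')-\operatorname{Ent}(\mu)\le\E\big[G(\xi')-\tfrac\rho2\|\xi'-\xi\|^2\big]\le\E\overline G(\xi).\qedhere
\]
\end{proof}

\begin{theorem}[Koteck\'y--Preiss \cite{KP}]\label{t:KP}
Consider countably many polymers with complex weights $z$ and nonnegative lengths, whose territories are nonempty subsets of a finite set of sites. Let $|\mathcal P|$ be the size of the territory of $\mathcal P$. Let $Z$ be the sum of $\prod z(\mathcal P_i)$ over the families with disjoint territories. Suppose that, for every site $t$,
\[
 \sum_{\mathcal P:\ t\in\text{territory of }\mathcal P}|z(\mathcal P)|\,e^{|\mathcal P|+a\len\mathcal P}\le1 .
\]
Then $Z\ne0$ and \eqref{e:exp} holds, with
\[
 \Phi(\mathcal C)=\sum_{\mathcal C'\subset\mathcal C}(-1)^{\#(\mathcal C\setminus\mathcal C')}\log Z_{\mathcal C'},
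\]
where $Z_{\mathcal C'}$ is the partition function of the polymers in $\mathcal C'$.
\end{theorem}

\end{document}
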